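# One photoacoustic measurement determines a generic sound speed and the source

Claude

*Autonomous unpublished manuscript*

**Abstract.** A long-standing problem in photoacoustic tomography asks whether the boundary trace of one wave determines both the sound speed and the initial pressure. We prove that it does for generic speeds, in every dimension $n\ge2$. For every nonzero source there is a dense $G_\delta$ set of smooth speeds for which the pair is determined among all bounded measurable speeds and all sources. The same holds almost surely after an arbitrarily small random perturbation of any speed. We assume no monotonicity, symmetry, convexity or non-trapping condition.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be bounded, open and connected, with smooth boundary. A *medium* is a real $q\in L^\infty(\mathbb R^n)$ that vanishes outside $\Omega$ and for which $\rho=1+q$ has a positive lower bound. The sound speed is $c=\rho^{-1/2}$. A *source* is a function $f\in H^1_0(\Omega)$, extended by zero.

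The operator $L=-\rho^{-1}\Delta$, with domain $H^2(\mathbb R^n)$, is self-adjoint in $L^2(\mathbb R^n,\rho\,dx)$. The wave $u(t)=\cos(t\sqrt L)f$ solves
$$\partial_t^2u=c^2\Delta u,\qquad u(0)=f,\qquad \partial_tu(0)=0 .$$
The *data* of $(q,f)$ are $u|_{[0,\infty)\times\partial\Omega}$. We call $(q,f)$ *identifiable* if no other pair consisting of a medium and a source has the same data.

### Previous results

The known uniqueness theorems for this problem in dimension $n\geq2$ impose structure on the two pairs being compared.

- Finch and Hickmann [FH] related the problem to transmission eigenvalues and treated radial non-trapping speeds.
- Liu and Uhlmann [LU] treated constant speeds and special sources.
- Knox and Moradifam [KM] treated the cases where $c_1^{-2}-c_2^{-2}$ is harmonic or has one sign, assuming $\int c^{-2}f\neq0$.
- Kian and Uhlmann [KU] allow any nonzero source in $\mathbb R^3$. They assume exponential local energy decay, and that the two speeds are ordered on each of finitely many disjoint compact sets and equal elsewhere.
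- Kian and Liu [KL] treated piecewise constant speeds with inclusions built from balls.
- Moradifam [M1] assumed a known relation $f=\mathcal F(x,c)$ and a convex foliation.

There are also results in one dimension [F]. Feizmohammadi and Krupchyk [FK] proved generic uniqueness for a *potential* and the initial data on a *known closed* manifold, where the principal part is known and the spectrum is discrete. The linearization of our problem is unstable in every Sobolev scale [SU], and the general problem is still described as open in [M1, M2].

### New results

Let $\mathcal Q$ be the set of media in $C^\infty(\mathbb R^n)$, with the $C^\infty$ topology. It is an open subset of a Fréchet space.

**Theorem 1.** *For every nonzero source $f$ there is a dense $G_\delta$ set of $q\in\mathcal Q$ for which $(q,f)$ is identifiable. Moreover, the identifiable pairs contain a dense $G_\delta$ subset of $\mathcal Q\times H^1_0(\Omega)$.*

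Only the true medium is generic. Nothing is assumed about the competing pair.

We deduce this from an almost sure statement. Fix $\chi\in C_c^\infty(B(0,1))$ with $0\le\chi\le1$ and $\chi\not\equiv0$. For $m\ge1$ let $\mathcal B_m$ be the set of *bumps*
$$\psi(x)=\chi(2^m(x-y)),\qquad y\in2^{-m}\mathbb Z^n,\quad \overline{B(y,2^{-m})}\subset\Omega .$$
Given a medium $q_0$, an integer $k\ge0$ and $\varepsilon>0$, put
$$q=q_0+\varepsilon\sum_{m\ge1}2^{-m(k+1)}\sum_{\psi\in\mathcal B_m}\alpha_\psi\psi ,\tag{1.1}$$
where the $\alpha_\psi$ are independent and uniform on $[-1,1]$. The series converges in $C^k$, and $\|q-q_0\|_{C^k}\le C_k\varepsilon$. We take $\varepsilon$ so small that $1+q$ has a positive lower bound independent of the sample.

**Theorem 2.** *For every $q_0,k,\varepsilon$ as above and every nonzero source $f$, the pair $(q,f)$ is almost surely identifiable.*

The proof also gives a result in scattering theory.

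**Theorem 3.** *Let $n\geq 3$ be odd. Almost surely, the restrictions to $\Omega$ of the resonant states of the medium (1.1) span a dense subspace of $H^1(\Omega)$.*

The exceptional sets in Theorems 1 and 2 may depend on $f$. We do not prove that *every* pair with $f\ne0$ is identifiable. We use the data for all positive times and claim no stability.

### Method

Our method has a parallel in the work of Dreier and Haltmeier [DH], who build on [FHR]. In even dimensions a free wave is obtained by an Abel transform from spherical means, and these vanish for radii larger than $\operatorname{diam}\Omega$. The infinite tail of the wave is therefore governed by an object of finite range. For constant speed, they use this to discard the tail.

We extract information from the tail. In the frequency domain the branches of the free resolvent differ by multiples of one entire operator $J$, a transform of the spherical means over $[0,\operatorname{diam}\Omega]$. We make the coefficient of $J$ a free complex parameter. For a variable speed, the wave depends nonlinearly on this parameter and has poles. In odd dimensions the same family contains the resonances.

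We show that, almost surely, the source excites every pole and the residues approximate all harmonic polynomials. An energy identity then gives uniqueness.

Several other ideas have precedents. Inner products computed from boundary data and tested on harmonic functions are used in the boundary control method [B, PBK]. Products of harmonic exponentials are due to Calderón [C]. Sjöstrand [S] used complex symmetry to control random multiplicative perturbations of non-self-adjoint operators. Klopp and Zworski [KZ] proved generic simplicity of resonances for potential perturbations.

### Conventions

We write $\langle v,w\rangle=\int_\Omega vw$, without conjugation, and $K^t$ for the corresponding transpose. Function spaces are over $\Omega$ unless stated otherwise. We use analytic Fredholm theory and trace class determinants as in [DZ, Appendices B, C], and the following standard results.

- **Strong unique continuation** [H, §17.2]. If $\phi\in H^2_{\rm loc}$ satisfies $|\Delta\phi|\le C|\phi|$ on a connected open set and vanishes to infinite order at a point, then $\phi=0$.
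- **The RAGE theorem** [RS]. If $L$ is self-adjoint without eigenvalues and $K$ is compact, then $T^{-1}\int_0^T\|Ke^{itL}v\|^2dt\to0$ as $T\to\infty$.
- **Markov's inequality** [K]. On a ball of radius $a$, a polynomial $p$ of degree at most $N$ satisfies $\sup|\nabla p|\le CN^2a^{-1}\sup|p|$.

Every point of $\overline\Omega$ lies in a closed ball of fixed radius contained in $\overline\Omega$. This gives the following property of the bumps.

**(B)** For all large $m$ and all $x\in\overline\Omega$, some $\psi\in\mathcal B_m$ is supported in $B(x,C2^{-m})$. Hence, by Lebesgue differentiation, a function in $L^1(\Omega)$ that is orthogonal to all bumps is zero.

## 2. A criterion for identifiability

Let $X(q,f)$ be the closed complex linear span of $\{u(t)|_\Omega:t\ge0\}$ in $H^1(\Omega)$.

**Proposition 2.1.** *If $X(q_1,f_1)$ contains all harmonic polynomials, then $(q_1,f_1)$ is identifiable.*

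*Proof.* Suppose that $(q_2,f_2)$ has the same data.

*Step 1: the waves agree outside $\Omega$.* For $s>0$,
$$\int_0^\infty e^{-st}u_j(t)\,dt=s(L_j+s^2)^{-1}f_j.\tag{2.1}$$
The difference $w\in H^2(\mathbb R^n)$ of these two functions has zero trace on $\partial\Omega$ and solves $(-\Delta+s^2)w=0$ outside $\overline\Omega$. Integration by parts shows that it vanishes there. Hence $u_1(t)=u_2(t)$ outside $\Omega$.

The functions $y\mapsto(y+s^2)^{-1}$ span a dense subspace of $C_0([0,\infty))$, the continuous functions vanishing at infinity. Therefore
$$\varphi(L_1)f_1=\varphi(L_2)f_2\quad\text{outside }\Omega,\qquad\varphi\in C_0([0,\infty)).\tag{2.2}$$

*Step 2: the spectral measures agree.* The operator $L_j$ has no eigenvalues. Indeed, an eigenfunction with positive eigenvalue vanishes outside a ball by Rellich's theorem, and then everywhere by unique continuation. An eigenfunction with eigenvalue zero would have zero gradient.

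For $\varphi\in C_0([0,\infty))$ the operator $1_\Omega\varphi(L_j)$ is compact. The RAGE theorem gives
$$\int_{\mathbb R^n}\rho_j|\varphi(L_j)f_j|^2=\lim_{T\to\infty}\frac1T\int_0^T\int_{\mathbb R^n\setminus\Omega}|e^{itL_j}\varphi(L_j)f_j|^2\,dx\,dt .$$
By (2.2), the right side is independent of $j$. Thus $f_1$ and $f_2$ have the same spectral measure $\mu$.

*Step 3: the interior energies agree.* Let $\varphi(y)=\sum_l a_l\cos(t_l\sqrt y)$ be a finite sum, and put $U_j=\varphi(L_j)f_j=\sum_l a_lu_j(t_l)$. Then
$$\int_{\mathbb R^n}\rho_j|U_j|^2=\int|\varphi|^2d\mu,\qquad \int_{\mathbb R^n}|\nabla U_j|^2=\int y|\varphi|^2d\mu .$$
Since $U_1=U_2$ outside $\Omega$, it follows that
$$\int_\Omega\rho_1|U_1|^2=\int_\Omega\rho_2|U_2|^2,\qquad\int_\Omega|\nabla U_1|^2=\int_\Omega|\nabla U_2|^2,\qquad U_1-U_2\in H_0^1(\Omega).\tag{2.3}$$

*Step 4: the Dirichlet principle.* Let $h$ be a harmonic polynomial, and choose such sums with $U_1^{(l)}\to h$ in $H^1(\Omega)$. By (2.3) applied to differences, $U_2^{(l)}$ converges in $H^1(\Omega)$ to some $\tilde h$. We have $\tilde h-h\in H_0^1(\Omega)$ and $\|\nabla\tilde h\|_{L^2}=\|\nabla h\|_{L^2}$. Since $h$ is harmonic,
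$$\|\nabla\tilde h\|_{L^2}^2=\|\nabla h\|_{L^2}^2+\|\nabla(\tilde h-h)\|_{L^2}^2 .$$
Thus $\tilde h=h$, and (2.3) gives $\int(q_1-q_2)|h|^2=0$. By polarization, $\int(q_1-q_2)hh'=0$ for all harmonic polynomials $h,h'$.

Given $\xi\in\mathbb R^n$, choose $\eta\perp\xi$ with $|\eta|=|\xi|$. The Taylor polynomials of $e^{(i\xi\pm\eta)\cdot x}$ are harmonic, so $\int(q_1-q_2)e^{2i\xi\cdot x}dx=0$. Hence $q_1=q_2$.

Finally, $(q_1,f_1-f_2)$ and $(q_1,0)$ now have the same data. Step 2 gives $f_1=f_2$. ∎

## 3. Spherical means and analytic continuation

For $\operatorname{Im}\lambda>0$ let
$$R_q(\lambda)=1_\Omega(-\Delta-\lambda^2\rho)^{-1}1_\Omega:L^2(\Omega)\to H^2(\Omega).$$
By (2.1), the Hahn–Banach theorem and uniqueness of Laplace transforms,
$$X(q,f)=\overline{\operatorname{span}}\,\{R_q(is)\rho f:s>0\}.\tag{3.1}$$

Let $J(\lambda)$ be the operator on $L^2(\Omega)$ with kernel $\int_{\mathbb S^{n-1}}e^{i\lambda\omega\cdot(x-y)}d\omega$. In terms of the spherical means $\mathcal Mh(x,r)$,
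$$J(\lambda)h(x)=|\mathbb S^{n-1}|\int_0^{\operatorname{diam}\Omega}\Big(\int_{\mathbb S^{n-1}}e^{i\lambda r\omega_1}d\omega\Big)\mathcal Mh(x,r)\,r^{n-1}dr .$$

The free resolvent $R_0(\lambda)$ has kernel $\frac i4\big(\frac{\lambda}{2\pi r}\big)^\nu H^{(1)}_\nu(\lambda r)$, where $r=|x-y|$ and $\nu=(n-2)/2$. The classical series for the Hankel function give, for a constant $\kappa=\kappa_n\ne0$:
$$n\text{ odd:}\qquad R_0\text{ is entire and }R_0(-\lambda)=R_0(\lambda)+\kappa\lambda^{n-2}J(\lambda);\tag{3.2}$$
$$n\text{ even:}\qquad R_0(\lambda)=E(\lambda)+\kappa\lambda^{n-2}(\log\lambda)J(\lambda),\quad E\text{ entire}.\tag{3.3}$$
By interior elliptic regularity, these statements hold for operators $L^2(\Omega)\to H^2(\Omega)$. Formula (3.3) is the frequency form of the relation between the tail and the spherical means.

Call $(z,\Gamma)$ a *free pair* if $z\in\mathbb C$, the operator $\Gamma:L^2\to H^2$ is bounded, $\Gamma^t=\Gamma$, and $(-\Delta-z)\Gamma=I$ in $\Omega$. Given $q$, put
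$$P=I-z\Gamma q,\qquad G=P^{-1}\Gamma\quad\text{when }P\text{ is invertible on }L^2 .$$
The operator $P$ is Fredholm of index zero, and
$$G^t=G,\qquad G=\Gamma(I+zqG),\qquad P^{-1}=I+zGq.\tag{3.4}$$

For $\operatorname{Im}\lambda>0$ and $\tau\in\mathbb C$, let $G_q(\lambda,\tau)$ be the operator $G$ of the free pair
$$\big(\lambda^2,\ R_0(\lambda)+\tau J(\lambda)\big).$$
The resolvent identity gives $G_q(\lambda,0)=R_q(\lambda)$.

We use the following entire families of free pairs, which we call *paths*.

- If $n$ is odd, there is one path: $\zeta\mapsto(\zeta^2,R_0(\zeta))$.
- If $n$ is even, there is one path for each $\lambda\in\{i,i/2,i/3,\dots\}$: $\ \zeta\mapsto(\lambda^2,R_0(\lambda)+\zeta J(\lambda))$.

Write $P_q(\zeta)$ and $\mathcal G_q(\zeta)$ for $P$ and $G$ along a path. For every medium, $P_q(0)$ is invertible. Hence $\mathcal G_q:L^2\to H^2$ is meromorphic on $\mathbb C$.

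For odd $n$, $\mathcal G_q$ is the continued resolvent, and the nonzero elements of $\ker P_q(\zeta)$ are the resonant states restricted to $\Omega$. In that case (3.2) gives
$$\mathcal G_q(\lambda)=G_q(\lambda,0),\qquad\mathcal G_q(-\lambda)=G_q(\lambda,\kappa\lambda^{n-2})\qquad(\operatorname{Im}\lambda>0).\tag{3.5}$$

**Lemma 3.1.** *If $g\in H^1(\Omega)^*$ annihilates $X(q,f)$, then $g(\mathcal G_q(\zeta)\rho f)\equiv0$ on every path.*

*Proof.* For odd $n$, use (3.1) and analytic continuation.

Let $n$ be even. Put $F(\lambda,\sigma)=g(G\rho f)$, where $G$ belongs to the free pair with $z=\lambda^2$ and $\Gamma=E(\lambda)+\sigma J(\lambda)$. The function $F$ is holomorphic on the set $V\subset\mathbb C^2$ where $P$ is invertible. This set is the complement of a proper analytic subset, so it is connected.

Substitute $\sigma=\kappa\lambda^{n-3}\xi$. Then $\lambda\Gamma=\lambda E+\kappa\lambda^{n-2}\xi J$ is entire in $(\lambda,\xi)$, and $P=I-\lambda(\lambda\Gamma)q$ equals $I$ at $\lambda=0$. Thus
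$$\Phi(\lambda,\xi)=\lambda F(\lambda,\kappa\lambda^{n-3}\xi)$$
extends holomorphically to a neighbourhood of $(0,0)$. By (3.1) and (3.3), $\Phi(\lambda,\lambda\log\lambda)=0$ for $\lambda=is$ with small $s>0$.

Suppose that $\Phi\not\equiv0$. Let $\Phi_l$ be its first nonzero homogeneous Taylor term, of degree $l$. Dividing by $\lambda^l$ gives
$$\Phi_l(1,\log\lambda)=O(|\lambda|\,|\log\lambda|^{l+1})\to0 .$$
This is impossible, because $\Phi_l(1,\cdot)$ is a nonzero polynomial and $|\log\lambda|\to\infty$. Hence $F$ vanishes on an open set, and so on all of $V$. By (3.3), every path belongs to this two-parameter family. ∎

## 4. A resolvent bound for random media

Fix $\operatorname{Im}\lambda>0$ and $\tau\in\mathbb C$, and put
$$z=\lambda^2,\qquad \Lambda=2+|\lambda|+(\operatorname{Im}\lambda)^{-1}+\log(1+|\tau|).$$
In this section, constants $C$ depend only on $n,\Omega,\chi,q_0,k,\varepsilon$ and may change from line to line.

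The free operator $\Gamma=R_0+\tau J$ can be exponentially large in $\Lambda$. The next estimate, of Wegner type, shows that a random medium removes this growth.

**Proposition 4.1.** *For the random medium (1.1),*
$$\mathbb E\,\|G_q(\lambda,\tau)\|_{L^2\to H^1}^{1/2}\le\Lambda^C,$$
*where the norm is set to zero if $G_q(\lambda,\tau)$ does not exist.*

### 4.1. Deterministic estimates

Let $q$ be any sample for which $G=G_q(\lambda,\tau)$ exists. Put
$$R=R_q(\lambda),\qquad M=G-R,\qquad A=I+zRq=(I-zR_0q)^{-1}.$$

Since $\operatorname{dist}(z,[0,\infty))\ge(\operatorname{Im}\lambda)^2$, the function $w=(-\Delta-z\rho)^{-1}h$ satisfies $\|w\|_{L^2(\mathbb R^n)}\le\Lambda^C\|h\|_{L^2}$. It also satisfies $(1-\Delta)w=(1+z\rho)w+h$. Finitely many applications of the $W^{2,p}$ estimate and Sobolev embedding therefore show that $R$ and $R_0$ have norm at most $\Lambda^C$ as maps $L^2\to H^2$ and $L^\infty\to C^1(\overline\Omega)$. Hence
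$$\|A\|+\|A^{-1}\|\le\Lambda^C\quad\text{on each of }L^2,\ C(\overline\Omega),\ C^1(\overline\Omega).\tag{4.1}$$

From $G=(R_0+\tau J)(I+zqG)$ we get
$$M=\tau AJ(I+zqG)=\tau AJ(A^t+zqM).$$
Transposing the first expression gives $M=\tau(I+zGq)JA^t$. Substituting this into the second gives
$$M=AWA^t,\qquad W=\tau J+\tau^2z\,Jq(I+zGq)J.\tag{4.2}$$
The kernel $W(x,y)$ is entire on $\mathbb C^{2n}$, because the kernel of $J$ is. Thus $M$ has the symmetric $C^1$ kernel $M(x,y)=A_xA_yW(x,y)$. Write $|M|_\infty=\max_{\overline\Omega\times\overline\Omega}|M(x,y)|$, and let $s_j(M)$ be the singular values of $M$ on $L^2$.

**Lemma 4.2.** *Let $T\ge1$ and $d=\Lambda+\log T$. If $|M|_\infty\le2T$, then*
$$\|M\|_{C^1(\overline\Omega\times\overline\Omega)}\le d^CT,\qquad\sum_js_j(M)\le d^CT,\qquad\sum_j\log(1+s_j(M))\le d^C .$$

*Proof.* Choose $a$ with $\overline\Omega\subset[-a,a]^n$. We have $\|G\|_{L^2\to L^2}\le\Lambda^C+CT\le e^{Cd}$. By (4.2), $|W|\le e^{Cd}$ on the polydisc of radius $4a$. Cauchy's estimates show that the Taylor polynomial $W_N$ of degree less than $N$ satisfies
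$$\|W-W_N\|_{C^1(\overline\Omega\times\overline\Omega)}\le e^{Cd}2^{-N}.\tag{4.3}$$

Choose $N\le Cd$ so that this error is at most $1$. Since $W=A_x^{-1}A_y^{-1}M$, (4.1) gives $|W_N|_\infty\le\Lambda^CT$. Markov's inequality on interior balls, in each variable, gives $\|W\|_{C^1}\le d^CT$. Applying (4.1) again proves the first bound.

For every $N$, the operator with kernel $W_N$ has rank at most $N^n$. By (4.1)–(4.3), $s_{N^n+1}(M)\le e^{Cd}2^{-N}$. Hence $\sum_{j>d^C}s_j(M)\le1$ for a suitable $C$. Each remaining singular value is at most $CT$. This proves the other two bounds. ∎

Fix $r=\Lambda^{-C}$ so small that $4r|z|(1+\|R\|_{L^2\to L^2})\le1$ for all samples.

**Lemma 4.3.** *In the setting of Lemma 4.2, let $\|\psi\|_\infty\le2$. Call $t\in\mathbb C$ singular if $I-z\Gamma(q+t\psi)$ is not invertible.*

*(a) There are at most $d^C$ singular points with $|t|\le r/2$.*

*(b) If $0<\eta\le r$ and there is no singular point with $|t|<\eta$, then*
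$$|\operatorname{tr}(M\psi M\psi)|\le d^C(\eta^{-2}+T).$$

*Proof.* For $|t|\le r$ we can factor
$$I-z\Gamma(q+t\psi)=P\,(I-tzR\psi)\,(I-K(t)),\qquad K(t)=tz(I-tzR\psi)^{-1}M\psi .$$
The first two factors are invertible, and $s_j(K(t))\le s_j(M)$ by the choice of $r$. The singular points are therefore the zeros of the holomorphic function $D(t)=\det(I-K(t))$. It satisfies
$$D(0)=1,\qquad\log|D(t)|\le\sum_j\log(1+s_j(M))\le d^C .$$
Jensen's formula gives (a).

In case (b), $\log D$ is holomorphic for $|t|<\eta$, vanishes at $0$, and has real part at most $d^C$. By Carathéodory's inequality, its coefficient of $t^2$ has modulus at most $2d^C\eta^{-2}$. Expanding $\log D=-\operatorname{tr}K-\frac12\operatorname{tr}K^2-\cdots$ shows that this coefficient is
$$-z^2\operatorname{tr}(R\psi M\psi)-\tfrac12z^2\operatorname{tr}(M\psi M\psi).$$
Lemma 4.2 gives $|\operatorname{tr}(R\psi M\psi)|\le d^CT$, and $|z|^{-2}\le\Lambda^4$. This proves (b). ∎

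### 4.2. Proof of Proposition 4.1

We first show that, for $T\ge1$ and $d=\Lambda+\log T$,
$$\mathbb P\big(G\text{ exists and }T\le|M|_\infty<2T\big)\le d^C/T.\tag{4.4}$$

*Step 1: a large kernel gives a large trace.* On this event, choose $(x_0,y_0)$ with $|M(x_0,y_0)|\ge T$. Choose $m$ with $d^{C_0}\le2^m<2d^{C_0}$, where $C_0$ is large. This $m$ does not depend on the sample.

By (B) and Lemma 4.2, there are $\psi_1,\psi_2\in\mathcal B_m$ such that $|M-M(x_0,y_0)|\le T/10$ on $\operatorname{supp}\psi_1\times\operatorname{supp}\psi_2$. Since the kernel is symmetric,
$$|\operatorname{tr}(M\psi_1M\psi_2)|=\Big|\iint M(x,y)^2\psi_1(x)\psi_2(y)\,dx\,dy\Big|\ge\frac{T^2}2\int\psi_1\int\psi_2 .$$

Let $\mathcal B_m'$ consist of the bumps in $\mathcal B_m$ and the sums of two distinct ones. It has at most $d^C$ elements. By polarization, there is a constant $C_1$ such that some $\psi\in\mathcal B_m'$ satisfies
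$$|\operatorname{tr}(M\psi M\psi)|\ge T^2d^{-C_1}.\tag{4.5}$$
Let $\mathcal E_\psi$ be the event that $G$ exists, $|M|_\infty\le2T$, and (4.5) holds. It suffices to prove $\mathbb P(\mathcal E_\psi)\le d^C/T$ for each $\psi\in\mathcal B'_m$.

*Step 2: a large trace gives a nearby singular point.* Put $\eta=d^{C_2}/T$. Choose $C_2$ large and then $C_3$ large. We may assume $T\ge d^{C_3}$, since otherwise (4.4) is trivial. Then $\eta\le r/4$, and the bound in Lemma 4.3(b) is smaller than $T^2d^{-C_1}$. So on $\mathcal E_\psi$ there is a singular point with $|t|<\eta$.

*Step 3: this is unlikely.* If $\psi=\psi_1$ is a single bump, freeze all variables except $\alpha_{\psi_1}$. If $\psi=\psi_1+\psi_2$, freeze $\alpha_{\psi_1}-\alpha_{\psi_2}$ and the variables of all other bumps. The samples then form a segment $q_*+t\psi$ of parameter length at most $2\varepsilon$, where $t=\varepsilon2^{-m(k+1)}\alpha_{\psi_1}$. Let $S$ be the set of $t$ for which $\mathcal E_\psi$ occurs.

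Cover the segment by at most $d^C$ intervals $I$ of length $r/4$. Suppose that $t_0\in S\cap I$. By Step 2, each $t\in S\cap I$ is within $\eta$ of a complex number $t'$ for which $I-z\Gamma(q_*+t'\psi)$ is not invertible. Such a $t'$ satisfies $|t'-t_0|\le r/2$. By Lemma 4.3(a), applied to $q_*+t_0\psi$, there are at most $d^C$ of these numbers.

Thus $|S\cap I|\le2\eta d^C$, and so $|S|\le d^C/T$. Since $\varepsilon^{-1}2^{m(k+1)}\le d^C$, Fubini's theorem gives $\mathbb P(\mathcal E_\psi)\le d^C/T$. This proves (4.4).

*Step 4: summation.* By Lemma 4.2, $\|G\|_{L^2\to H^1}\le d^CT$ whenever $|M|_\infty\le2T$. Summing (4.4) over $T=2^j$ gives
$$\mathbb E\|G\|_{L^2\to H^1}^{1/2}\le\Lambda^C+\sum_{j\ge0}(\Lambda+j)^C2^{-j/2}\le\Lambda^{C'} .\qquad∎$$

### 4.3. A Liouville property

**Corollary 4.4.** *Almost surely, the following holds on every path and for all $g\in H^1(\Omega)^*$ and $h\in L^2(\Omega)$. If $F(\zeta)=g(\mathcal G_q(\zeta)h)$ is entire, then $F$ is a polynomial when $n$ is odd and a constant when $n$ is even.*

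*Proof.* There are countably many paths, so fix one. For integers $N\ge3$ put
$$\mathfrak m(N)=\frac1{2\pi}\int_0^{2\pi}\log\big(1+\|\mathcal G_q(Ne^{i\theta})\|_{L^2\to H^1}\big)\,d\theta .$$
The finitely many poles on the circle do not affect the integral. Proposition 4.1 and Jensen's inequality bound the expected integrand by $C\log\Lambda$.

For odd $n$, (3.5) gives $\Lambda\le C(N+|\sin\theta|^{-1})$. For even $n$, we have $\Lambda\le C_\lambda\log N$. Hence $\mathbb E\,\mathfrak m(N)\le C\ell(N)$, where $\ell(N)=\log N$ for odd $n$ and $\ell(N)=\log\log N$ for even $n$. By Fatou's lemma, almost surely
$$\liminf_{N\to\infty}\mathfrak m(N)/\ell(N)<\infty .$$
This event does not depend on $g$ or $h$.

If $F$ is entire, Poisson's inequality for the subharmonic function $\log^+|F|$ gives
$$\log\max_{|\zeta|\le N/2}|F|\le3\,\mathfrak m(N)+C_{g,h}.$$
Along a sequence $N\to\infty$, the maximum is therefore bounded by a fixed power of $N$ when $n$ is odd, and of $\log N$ when $n$ is even. Cauchy's estimates finish the proof. ∎

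## 5. The source excites every pole

We need the following consequence of unique continuation.

**(Z)** A nonzero solution $\phi\in H^2(\Omega)$ of $(\Delta+z\rho)\phi=0$ is nonzero almost everywhere.

Indeed, $\phi$ is $C^1$ in $\Omega$. Suppose that $x_0$ is a density point of its zero set. Then every point of $B(x_0,a)$ is within $o(a)$ of a zero as $a\to0$. The interior gradient estimate gives
$$\sup_{B(x_0,a)}|\phi|\le o(a)\sup_{B(x_0,2a)}|\nabla\phi|\le o(1)\sup_{B(x_0,4a)}|\phi| .$$
So $\phi$ vanishes to infinite order at $x_0$, a contradiction.

**Proposition 5.1.** *Fix a nonzero source $f$. Almost surely, the following holds on every path, at every $\zeta_0$ where $P_q(\zeta_0)$ is not invertible. The kernel of $P_q(\zeta_0)$ is spanned by one function $\phi$, and near $\zeta_0$*
$$\mathcal G_q(\zeta)=\frac{\gamma\,\phi\,\langle\phi,\cdot\rangle}{\zeta-\zeta_0}+\text{holomorphic},\qquad\gamma\ne0,\qquad\langle\rho f,\phi\rangle\ne0 .$$

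*Proof.* Fix a path. Write $P=P_q(\zeta_0)$, $P'=\partial_\zeta P_q(\zeta_0)$ and $\mathcal N=\ker P$. Each $\phi\in\mathcal N$ satisfies
$$\phi=z\Gamma q\phi,\qquad(\Delta+z\rho)\phi=0\ \text{ in }\Omega,\qquad P^t(q\phi)=0.\tag{5.1}$$
In particular, $z\ne0$ if $\mathcal N\neq0$. Since $P$ has index zero and multiplication by $q$ is injective on $\mathcal N$, we have $\ker P^t=q\mathcal N$.

*Step 1: almost surely, the kernels can be differentiated.* For a bump $\psi$, call $q$ *$\psi$-regular* if the following holds at every $\zeta_0$ with $\mathcal N\ne0$. There is $a_\psi\in\mathbb C$ such that, for every $\phi\in\mathcal N$, some $\dot\phi\in L^2$ satisfies
$$P\dot\phi=z\Gamma\psi\phi-a_\psi P'\phi\tag{5.2}$$
and, in case $\rho f$ annihilates $\mathcal N$, also
$$\langle\rho f,\dot\phi\rangle=-\langle\psi f,\phi\rangle.\tag{5.3}$$

We claim that on each line $q_t=q+t\psi$ through a medium, all but countably many of the media are $\psi$-regular. Consider
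$$Z=\{(\zeta,t)\in\mathbb C^2:\ker P_{q_t}(\zeta)\ne0\}.$$
Locally, a Schur complement reduces $P_{q_t}(\zeta)$ to a finite holomorphic square matrix. Since $Z\ne\mathbb C^2$, it is empty or an analytic curve. Removing its countably many singular points leaves countably many connected Riemann surfaces $Y$.

If $t$ is constant on $Y$, then $P_{q_t}(\zeta)$ fails to be invertible on a nondiscrete set of $\zeta$. Hence $q_t$ is not a medium, and we may ignore $Y$.

From every other $Y$, remove the zeros of $dt$ and the points where the dimension of the kernel exceeds its minimum on $Y$. These sets are discrete. On the connected remainder, the kernels form a holomorphic vector bundle, and $\phi\mapsto\langle(1+q_t)f,\phi\rangle$ is a holomorphic section of its dual. Unless this section vanishes identically, remove its zeros too.

We have removed countably many points in total. Near any remaining point, $Z$ is a holomorphic graph $\zeta=\zeta(t)$, and every kernel element extends to a holomorphic family with $P_{q_t}(\zeta(t))\phi(t)=0$. Differentiating gives (5.2), with $a_\psi=\zeta'(t)$. If the section vanishes at this point, then $\langle(1+q_t)f,\phi(t)\rangle\equiv0$, and differentiating gives (5.3). This proves the claim.

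The set of irregular samples is measurable for the completed probability measure. Indeed, on each set of pairs $(\zeta_0,q)$ where $\dim\mathcal N$ is constant, the kernel and the Moore–Penrose inverse of $P$ vary continuously. There, (5.2)–(5.3) reduce locally to a finite linear system with continuous coefficients. The irregular samples thus form the projection of a Borel set.

By Fubini's theorem, $q$ is almost surely $\psi$-regular for every bump $\psi$. Fix such a $q$ and a point $\zeta_0$ with $\mathcal N\ne0$.

*Step 2: the pole is simple and has rank one.* Put $\beta(\phi,\phi')=\langle P'\phi,q\phi'\rangle$ for $\phi,\phi'\in\mathcal N$. Pairing (5.2) with $q\phi'$ and using (5.1) gives
$$\int\psi\phi\phi'=a_\psi\,\beta(\phi,\phi')\qquad\text{for every bump }\psi.\tag{5.4}$$
Fix $\phi\ne0$. If $\beta(\phi,\phi')=0$, then $\phi\phi'=0$ by (B), and so $\phi'=0$ by (Z). The linear functional $\beta(\phi,\cdot)$ is therefore injective on $\mathcal N$. Hence $\mathcal N=\mathbb C\phi$ and $\beta_0:=\beta(\phi,\phi)\ne0$.

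The Schur complement at $\zeta_0$ is now a scalar function with a simple zero, so
$$P_q(\zeta)^{-1}=\frac{\phi\,\langle q\phi,\cdot\rangle}{\beta_0(\zeta-\zeta_0)}+\text{holomorphic}.$$
Since $\Gamma q\phi=\phi/z$, this gives the stated expansion of $\mathcal G_q$, with $\gamma=1/(z\beta_0)$. By (3.4) it holds for operators into $H^2$.

*Step 3: the pole is excited.* Suppose that $\langle\rho f,\phi\rangle=0$. By the Fredholm alternative, there is $b\in L^2$ with $P^tb=b-zq\Gamma b=\rho f$. The function $w=\Gamma b$ then satisfies
$$(-\Delta-z\rho)w=\rho f\quad\text{in }\Omega.$$
By (5.3), (5.2) and (5.4), every bump $\psi$ satisfies
$$-\int\psi f\phi=\langle b,P\dot\phi\rangle=z\int\psi w\phi-\delta\int\psi\phi^2,\qquad\delta=\langle b,P'\phi\rangle/\beta_0 .$$
The number $\delta$ is independent of $\psi$. By (B) and (Z), $f=\delta\phi-zw$ in $\Omega$.

Applying $-\Delta-z\rho$ gives $-\Delta f-z\rho f=-z\rho f$. Thus $f$ is harmonic in $\Omega$. Since $f\in H_0^1(\Omega)$, it is zero, a contradiction. ∎

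## 6. Proofs of the theorems

**Proof of Theorem 2.** Take a sample satisfying Corollary 4.4 and Proposition 5.1. Let $g\in H^1(\Omega)^*$ annihilate $X(q,f)$. By Proposition 2.1 and the Hahn–Banach theorem, it suffices to show that $g$ annihilates all harmonic polynomials.

By Lemma 3.1, $g(\mathcal G_q(\zeta)\rho f)\equiv0$ on every path. Its residue at a pole is $\gamma\,g(\phi)\langle\phi,\rho f\rangle$, so $g(\phi)=0$. It follows that
$$F_h(\zeta)=g(\mathcal G_q(\zeta)h)\ \text{ is entire for every }h\in L^2(\Omega).\tag{6.1}$$

*Odd $n$.* By Corollary 4.4, $F_h$ is a polynomial. The energy estimate gives $\|R_q(is)\|_{L^2\to H^1}=O(1/s)$ as $s\to\infty$, so $F_h=0$.

Let $w\in H^1(\mathbb R^n)$ solve
$$\int_{\mathbb R^n}(\nabla w\cdot\nabla v+\rho wv)=g(v|_\Omega)\qquad\text{for all }v\in H^1(\mathbb R^n).$$
Taking $v=(-\Delta+\rho)^{-1}h$ gives $\langle w,h\rangle=F_h(i)=0$ for all $h\in L^2(\Omega)$. Thus $w|_\Omega=0$. Taking $v=\overline w$ then gives $w=0$. Since restriction maps $H^1(\mathbb R^n)$ onto $H^1(\Omega)$, we conclude that $g=0$.

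*Even $n$.* Fix the path with $\lambda=i/m$. By Corollary 4.4, $F_h$ is constant. By (4.2),
$$0=F_h'(0)=g(AJA^th),\qquad A=A(\lambda)=(I-\lambda^2R_0(\lambda)q)^{-1}.$$
Since $A^t$ is invertible on $L^2$, we have $g(AJh)=0$ for all $h$. Put $b(\omega)=g(Ae^{i\lambda\omega\cdot x})$. Then
$$\int_{\mathbb S^{n-1}}b(\omega)e^{-i\lambda\omega\cdot y}d\omega=0$$
for $y\in\Omega$, and hence for all $y$ by analyticity. Differentiating at $y=0$ shows that $b$ is orthogonal to all polynomials.

Let $p$ be a homogeneous harmonic polynomial of degree $l$. The Funk–Hecke formula gives a constant $c_l\ne0$ such that
$$p_\lambda(x):=\frac1{c_l\lambda^l}\int_{\mathbb S^{n-1}}p(\omega)e^{i\lambda\omega\cdot x}d\omega\ \longrightarrow\ p(x)\quad\text{in }C^1(\overline\Omega)\text{ as }\lambda\to0 .$$
We have just shown that $g(A(\lambda)p_\lambda)=0$ for $\lambda=i/m$. By (3.3), $A(i/m)\to I$ in operator norm on $H^1(\Omega)$. Letting $m\to\infty$ gives $g(p)=0$. ∎

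**Proof of Theorem 3.** Suppose that $g$ annihilates all resonant states. The pole expansion in Proposition 5.1, applied with any fixed nonzero source, gives (6.1). The argument for odd $n$ above then gives $g=0$. ∎

**Proof of Theorem 1.** Let $h_1,h_2,\dots$ be a basis of the harmonic polynomials, and put
$$\mathcal U_{j,l}=\{(q,f):\operatorname{dist}_{H^1}(h_j,X(q,f))<1/l\}.$$
Each vector $R_q(is)\rho f\in H^1$ depends continuously on $(q,f)\in L^\infty\times H_0^1$. By (3.1), $\mathcal U_{j,l}$ is therefore open in this topology.

Fix $f\ne0$, $q_0\in\mathcal Q$, an integer $k$ and a small $\varepsilon>0$. The proof of Theorem 2 provides a sample $q$ of (1.1) with $(q,f)\in\mathcal U_{j,l}$. The partial sums of (1.1) belong to $\mathcal Q$, lie within $C_k\varepsilon$ of $q_0$ in $C^k$, and converge uniformly to $q$. By openness, a sufficiently long partial sum $q'$ also satisfies $(q',f)\in\mathcal U_{j,l}$.

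Since $k$ and $\varepsilon$ are arbitrary, the set $\{q\in\mathcal Q:(q,f)\in\mathcal U_{j,l}\}$ is open and dense in $\mathcal Q$. It follows also that $\mathcal U_{j,l}\cap(\mathcal Q\times H_0^1)$ is open and dense in $\mathcal Q\times H^1_0$. Intersecting over $j$ and $l$, Baire's theorem and Proposition 2.1 give both assertions. ∎
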